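\documentclass{article}

\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}

\newcommand{\cx}{\mathbb{C}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\ratls}{\mathbb{Q}}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\proj}{\mathbb{P}}
\newcommand{\half}{\mathbb{H}}
\newcommand{\Ord}{\mathcal{O}}
\newcommand{\RM}{\mathcal{RM}_{\mathcal{O}}}
\newcommand{\moduli}{\mathcal{M}_g}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cD}{\check{D}}
\newcommand{\bD}{\check{\mathbf{D}}}
\newcommand{\bG}{\mathbf{G}}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
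\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Finiteness of families of Jacobians \\ with real multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

How many families of curves of genus $g$ have Jacobians with real multiplication, and how large can they be? Let $\Ord$ be an order in a totally real field of degree $g$. The principally polarized complex abelian varieties of dimension $g$ with real multiplication by $\Ord$ form finitely many Hilbert modular varieties, each of dimension $g$. The question concerns their preimage $\RM$ in the moduli space of curves $\moduli$.

Building on work of Hain \cite{Hain}, de Jong and Zhang \cite{dJZ} proved that $\dim \RM<g$ for $g\geq 5$. Bainbridge and M\"oller \cite{BM} completed the case $g=4$ and asked for the actual dimension, especially for large $g$. These theorems are cases of the Coleman--Oort conjecture; see \cite{MO} for a survey and the recent preprint \cite{Chen} for $g\geq 1000$. In the other direction, Ellenberg \cite{Ell} found three-dimensional families in arbitrarily large genus.

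Our main result says that such families are exceptional. Call an irreducible component of $\RM$ \emph{primitive} if it contains a curve whose Jacobian has endomorphism ring isomorphic to $\Ord$. Define $\delta(g)$ by the following table.
\[
\begin{array}{c|cccccc}
g & 4&5&6&7&8&\geq 9\\ \hline
\delta(g) & 3&2&2&0&1&0
\end{array}
\]

\begin{theorem}
\label{thm:finite}
Fix $g\geq 4$ and let $\Ord$ range over all orders in all totally real fields of degree $g$. Altogether, only finitely many primitive components of the loci $\RM$ have dimension greater than $\delta(g)$. For $g=4,5,6$, infinitely many have dimension exactly $\delta(g)$.
\end{theorem}

\begin{cor}
\label{cor:finite}
Let $g=7$ or $g\geq 9$. For all but finitely many orders $\Ord$ in totally real fields of degree $g$, there are only finitely many curves of genus $g$ whose Jacobian has endomorphism ring $\Ord$. For hyperelliptic curves this holds for every $g\geq 5$.
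\end{cor}

The main step is a bound which holds for real multiplication by a field of any degree. It applies to every order and to every component, primitive or not.

\begin{theorem}
\label{thm:bound}
Let $\Ord$ be an order in a totally real field of degree $n$, and let $g=mn\geq 2$. The locus $\RM\subset\moduli$ of curves whose Jacobian has real multiplication by $\Ord$ satisfies
\[
\dim \RM\leq 3m-1 \quad\text{if } m\geq 2, \qquad\qquad \dim\RM\leq 3\quad\text{if } m=1.
\]
For its intersection with the hyperelliptic locus the bounds are $2m-1$ and $2$. If $m\leq 2$ and $2n+1\geq 7$ is prime, the bound for $\dim\RM$ is attained by some $\Ord$.
\end{theorem}

The case $m=1$ contains the theorems of \cite{dJZ} and \cite{BM}. For general $m$, the result should be compared with the bound $2g-2$ of Ciliberto, van der Geer and Teixidor i Bigas \cite{CGT} for families of Jacobians with some extra endomorphism.

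The geometric part of the Zilber--Pink conjecture \cite{DR,Gao,BKU} shows that the unexpectedly large, positive-dimensional components are not Zariski dense in $\moduli$. For prime $g$ it already gives the finiteness in Theorem~\ref{thm:finite}. For composite $g$, infinitely many components may lie inside the locus of real multiplication by a subfield, and in genus six this does happen. Theorem~\ref{thm:bound} shows that for $g\geq 9$ these intermediate loci are too small.

The proof of Theorem~\ref{thm:bound} uses neither lattices in mapping class groups nor the boundary of $\moduli$. We work on \emph{isoperiodic leaves}, the analytic subsets of a family along which some holomorphic one-forms have constant periods. Fixing the periods of an eigenform imposes at most $m$ conditions, so in a family which is too large we can fix three forms and still move. By the Ax--Schanuel theorem, the corresponding part of the Ceresa cycle then has no monodromy. This controls the deformation of the curve along a leaf on which only two forms are fixed. We deduce that these two forms are pulled back from a constant curve, which gives a contradiction.

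Several ideas here come from earlier work. Adjoint forms and their relation to the Ceresa cycle are due to Collino and Pirola \cite{CP}. They are combined with the Castelnuovo--de Franchis argument in \cite{GST,PT}. The Ax--Schanuel theorem was applied to Betti maps in \cite{ACZ} and to the Ceresa cycle in \cite{GZ}.

Two problems remain open. For $m\geq 3$ our examples have dimension $2m+1$. We expect this to be the optimal bound for $n\geq 2$, but we do not prove it. We also do not know whether $\delta(8)$ can be replaced by $0$. This would follow if no five-dimensional family of genus eight curves had real multiplication by a quartic field.

Section~\ref{sec:monodromy} attaches a number $\mu$ to the monodromy group of a family and bounds it in the presence of real multiplication. Section~\ref{sec:leaves} estimates the Zariski closures of isoperiodic leaves. In Section~\ref{sec:reduction} we reduce all upper bounds to two propositions on adjoint forms, which are proved in Sections~\ref{sec:ceresa} and~\ref{sec:discs}. The last section constructs the components which show sharpness.

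\section{Monodromy of the real multiplication locus}
\label{sec:monodromy}

In this section we collect the facts about monodromy groups which are used later. Throughout, $g\geq 2$ and $\Ord$ is an order in a totally real field $F$ whose degree divides $g$.

\paragraph{The real multiplication locus.}

\emph{Real multiplication} by $\Ord$ on a polarized abelian variety $A$ is a unital embedding $\Ord\to\End(A)$ whose image is fixed by the Rosati involution. Endomorphisms of bounded Rosati norm are parametrized by a scheme finite over the base, so $\RM$ is a closed algebraic subset of $\moduli$.

\paragraph{Families.}

A \emph{family} is a smooth proper family of genus $g$ curves $X_x$, with a section, over a smooth connected quasi-projective variety $B$ such that $B\to\moduli$ is quasi-finite. We call it \emph{hyperelliptic} if the fibers are hyperelliptic and the section consists of Weierstrass points. Each component of $\RM$ is dominated by a family on whose relative Jacobian $\Ord$ acts. Each component of the hyperelliptic part of $\RM$ is dominated by a hyperelliptic family with such an action.

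Fix $b\in B$ and a small ball $B_0$ around $b$. For $x\in B_0$ we identify $H^1(X_x,\ratls)$ with $H=H^1(X_b,\ratls)$, so that the holomorphic one-forms on $X_x$ form a Lagrangian subspace $H^{1,0}_x\subset H_\cx$. The \emph{monodromy group} $G\subset\Sp(H)$ is the identity component of the Zariski closure of the image of $\pi_1(B)$. Passing to a finite \'etale cover, we assume that this closure is connected.

We use the following facts, due to Deligne and Andr\'e \cite{Andre}. Outside a countable union of proper analytic subsets, the Mumford--Tate group of $X_x$ is a fixed group $\MT$. Such points are called \emph{Hodge generic}, and until Section~\ref{sec:examples} we take $b$ to be one. The group $G$ is semisimple and normal in $\MT$. The period map $\varphi(x)=H^{1,0}_x$ sends $B_0$ to the flag variety
\[
\cD=G(\cx)\cdot H^{1,0}_b .
\]
In particular, if $G$ is trivial, then $\dim B=0$ by the Torelli theorem.

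\paragraph{Blocks.}

Let $h$ be the projection of $H_\cx$ onto $H^{1,0}_b$ along $H^{0,1}_b$. It normalizes $\fg=\Lie(G)_\cx$. Hence
\[
h=h_0+\sum_\fa h_\fa,
\]
where $\fa$ runs over the simple ideals of $\fg$, $h_\fa\in\fa$, and $h_0$ commutes with $\fg$. All these elements are semisimple. Let $\fg^{\rm nc}$ be the sum of the ideals with $h_\fa\neq 0$. The other ideals preserve $H^{1,0}_b$, so the connected group with Lie algebra $\fg^{\rm nc}$ acts transitively on $\cD$.

Fix a decomposition of $H_\cx$ into irreducible modules for $\fg^{\rm nc}+\cx h_0$. We call the summands \emph{blocks}. They are stable under $h$, so every $\Pi\in\cD$ is the direct sum of its intersections with the blocks. A \emph{pure form} at $x\in B_0$ is a nonzero element of $H^{1,0}_x$ which lies in a block. The pure forms at $x$ span $H^{1,0}_x$.

A block $E$ is a tensor product of irreducible modules for the simple ideals of $\fg^{\rm nc}$. At most one of these modules is nontrivial, because $h$ has only two eigenvalues. If all are trivial, $E\cap\Pi$ does not depend on $\Pi$. Otherwise $E$ is a nontrivial irreducible module for a single ideal $\fa\subset\fg^{\rm nc}$. We then call $E$ \emph{moving} and say that it \emph{belongs} to the $\ratls$-simple factor of $G$ whose complex Lie algebra contains $\fa$. We put
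\[
c(E)=\dim E/(E\cap\Pi).
\]
On a moving block, $h_\fa$ has exactly two eigenvalues, and $c(E)$ is the multiplicity of the smaller one. If $E$ is self-dual as an $\fa$-module, the eigenvalues are $\pm\frac12$. In that case $c(E)=\frac12\dim E$, and $E\cap\Pi$ is maximal isotropic for the invariant bilinear form on $E$.

Every $\ratls$-simple factor $G_s$ of $G$ has a moving block. Otherwise $G_s(\reals)$ would preserve the Hodge metric and be compact. The image of $\pi_1(B)$ in the adjoint group of $G_s$ lies in an arithmetic subgroup and would be finite, although it is Zariski dense.

\paragraph{The size of the monodromy group.}

For a nontrivial irreducible module $E$ over a complex simple Lie algebra, let $\rho(E)=\frac12\dim E$ if $E$ is self-dual and $\rho(E)=\dim E-1$ otherwise. For a $\ratls$-simple factor $G_s$, let $\mu(G_s)$ be the maximum of $\rho(E)$ over all simple ideals $\fa\subset\Lie(G_s)_\cx$ and all nontrivial irreducible $\fa$-submodules $E\subset H_\cx$. For a product of $\ratls$-simple factors we define $\mu$ as the sum over the factors.

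The number $\mu(G)$ depends only on the subgroup $G\subset\Sp(H)$. A moving block belonging to $G_s$ satisfies
\[
1\leq c(E)\leq\rho(E)\leq\mu(G_s).
\]

\begin{lemma}
\label{le:mu}
If a family has real multiplication by an order in a field $F$ of degree $g/m$, then $\mu(G)\leq m$.
\end{lemma}

\begin{proof}
The eigenspaces of $F$ on $H_\cx$ are symplectic $\fg$-modules of dimension $2m$, and the automorphisms of $\cx$ permute them transitively. Let $V$ be one of them. For each $s$ we can therefore find a simple ideal $\fa_s\subset\Lie(G_s)_\cx$ and an irreducible $\fa_s$-submodule $E_s\subset V$ with $\rho(E_s)=\mu(G_s)$.

Decompose $V$ into irreducible modules $I=\bigotimes_s I_s$ for $\bigoplus_s\fa_s$. Let $n_s$ be the sum of $\dim I_s$ over those summands $I$ for which $I_s$ is nontrivial. A product of integers $\geq 2$ is at least their sum, so $\sum_s n_s\leq 2m$. Since $V$ is self-dual, both $E_s$ and $E_s^*$ occur among the $I_s$. Hence $n_s\geq 2\rho(E_s)$.
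\end{proof}

\section{Properties of isoperiodic leaves}
\label{sec:leaves}

For a subspace $W\subset H_\cx$ put
\[
\cD(W)=\{\Pi\in\cD: W\subset \Pi\},\qquad B_0(W)=\varphi^{-1}(\cD(W)).
\]
A \emph{leaf} of $W$ is an irreducible component of the analytic set $B_0(W)$. Along a leaf, the classes in $W$ are holomorphic forms with constant periods. We call a leaf \emph{dense} if it is Zariski dense in $B$.

\paragraph{The Ax--Schanuel theorem.}

We need the following special case of the theorem of Chiu \cite{Chiu} and Gao--Klingler \cite{GK}. It also follows by applying \cite[Theorem~1.3]{BT} to the preimage of $Y$ in the period torsor.

\begin{theorem}
\label{thm:AS}
Consider an admissible, graded-polarizable variation of integral mixed Hodge structure on $B$, with connected algebraic monodromy group $\bG$. Its period map sends $B_0$ to the $\bG(\cx)$-orbit $\bD$ of the Hodge filtration at $b$. Let $\Lambda\subset B_0$ be an irreducible analytic subset which is Zariski dense in $B$. If the image of $\Lambda$ lies in an irreducible algebraic subvariety $Y\subset\bD$, then
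\[
\codim_B\Lambda\geq\codim_{\bD}Y .
\]
\end{theorem}

\begin{lemma}
\label{le:codim}
Let $\Lambda$ be a dense leaf of $W$, and let $Y$ be an irreducible component of $\cD(W)$ containing $\varphi(\Lambda)$. Then $\codim_B\Lambda=\codim_{\cD}Y$.
\end{lemma}

\begin{proof}
The leaf is a component of $\varphi^{-1}(Y)$, and $B_0$ and $\cD$ are smooth. Thus $\codim\Lambda\leq\codim Y$. The reverse inequality is Theorem~\ref{thm:AS} for the variation $H$.
\end{proof}

\paragraph{Zariski closures of leaves.}

Let $\omega_1,\dots,\omega_r$ be pure forms at some point, where $r\geq 2$, and let $G''$ be a product of $\ratls$-simple factors of $G$. Write $E_i$ for the block containing $\omega_i$. The \emph{cost} of these forms in $G''$ is the sum of $c(E_i)$ over those $i$ for which $E_i$ is moving and belongs to a factor of $G''$. We subtract one from this sum if $E_1=E_2$ is such a block and is self-dual.

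\begin{prop}
\label{prop:closure}
Let $W$ be spanned by pure forms $\omega_1,\dots,\omega_r$ at a Hodge generic point $x$, and let $\Lambda$ be a leaf of $W$ through $x$. Let $B'$ be the smooth locus of the Zariski closure of $\Lambda$. Then the monodromy group $G'$ of $B'$ is a product of $\ratls$-simple factors of $G$. If $G''$ is the product of the other factors, then $\dim B-\dim B'$ is at most the cost of the forms in $G''$.
\end{prop}

\begin{proof}
A very general point of $\Lambda$ is Hodge generic, lies in $B'$, and lies on no other leaf of $W$. Using it as a base point, we see that $G'\subset G$ is normal in $\MT$, hence in $G$. This proves the first claim.

Write $\cD=\cD'\times\cD''$ according to $G=G'G''$. The condition $\omega_i\in\Pi$ holds for all $\Pi$ if $E_i$ is not moving. Otherwise it involves only the factor to which $E_i$ belongs. Hence $\cD(W)=Y'\times Y''$ for closed subsets $Y'\subset\cD'$ and $Y''\subset\cD''$.

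Each form whose block belongs to $G''$ defines a section of the bundle $E_i/(E_i\cap\Pi)$ of rank $c(E_i)$ on $\cD''$, and $Y''$ is the common zero locus of these sections. Suppose that $E_1=E_2=E$ is self-dual. Where $\omega_1\in\Pi$, the class of $\omega_2$ in $E/(E\cap\Pi)=(E\cap\Pi)^*$ annihilates $\omega_1$, since both forms lie in the isotropic space $E\cap H^{1,0}_x$. There it is a section of a subbundle of rank $c(E)-1$. In all cases, the codimension of every component of $Y''$ is at most the cost.

Near our base point, the period map of $B'$ takes values in $\cD'\times\{y''\}$ for a point $y''\in Y''$. By Lemma~\ref{le:codim}, applied to $B'$, there is a component $Y_0'$ of $Y'$ with
\[
\varphi(\Lambda)\subset Y_0'\times\{y''\}\quad\text{and}\quad \dim B'-\dim\Lambda=\codim Y'_0 .
\]
Let $Y_0''$ be a component of $Y''$ through $y''$. Then $\Lambda$ is a component of $\varphi^{-1}(Y_0'\times Y_0'')$, so
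\[
\dim B-\dim\Lambda\leq\codim Y_0'+\codim Y_0'' .
\]
Subtracting gives $\dim B-\dim B'\leq\codim Y_0''$.
\end{proof}

\begin{lemma}
\label{le:pair}
Suppose that $G$ is nontrivial. There are linearly independent pure forms $\omega_1,\omega_2$ at $b$, with $\omega_1$ in a moving block, whose cost in every nontrivial $G''$ is at most $2\mu(G'')$, and at most $2\mu(G'')-1$ if $\mu(G)\geq 2$.
\end{lemma}

\begin{proof}
The first bound holds for any pair, so assume $\mu(G)\geq 2$. If $G$ is not $\ratls$-simple, choose the two forms in moving blocks belonging to different factors. Their cost is at most $\mu(G'')$.

Now let $G$ be $\ratls$-simple. If a moving block has $c(E)<\mu(G)$, choose $\omega_1$ in it and let $\omega_2$ be any independent pure form. Otherwise every moving block has $c(E)=\rho(E)=\mu(G)$. Such a block is self-dual, since $c(E)=\dim E-1$ would force a block isomorphic to $E^*$ to have $c=1$. Thus $\dim(E\cap H_b^{1,0})=\mu(G)\geq 2$, and we choose both forms in $E$.
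\end{proof}

\paragraph{Adjoint forms.}

Let $\Delta\to B_0(W)$ be a holomorphic map from a disc with coordinate $t$. Let $\cX\to\Delta$ be the induced family of curves, $\cJ\to\Delta$ its relative Jacobian, and $j\colon\cX\to\cJ$ the Abel--Jacobi map defined by the section.

As a family of real tori, $\cJ$ is canonically a product $J\times\Delta$. Each $\theta\in H_\cx$ is a translation-invariant one-form on $J$ and pulls back to a closed one-form $\tilde\theta$ on $\cJ$. For $\eta\in W$ the form $\tilde\eta$ is holomorphic. Indeed, on the covering of $\cJ$ by the vector bundle with fibers $(H_t^{1,0})^*$, it is the differential of evaluation at $\eta$.

For $\eta_1,\eta_2\in W$ we can therefore write
\begin{equation}
\label{eq:adjoint}
j^*(\tilde\eta_1\wedge\tilde\eta_2)=dt\wedge\gamma_t(\eta_1,\eta_2),
\end{equation}
where $\gamma_t(\eta_1,\eta_2)$ is a holomorphic one-form on $X_t$ depending holomorphically on $t$. This is the \emph{adjoint form} of \cite{CP}. We say that $W$ satisfies the \emph{adjoint condition} on $\Delta$ if $\gamma_t(\eta_1,\eta_2)\in W$ for all $\eta_1,\eta_2\in W$ and all $t$.

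\section{Reduction to the adjoint condition}
\label{sec:reduction}

In this section we deduce the upper bounds of the introduction from two propositions about the adjoint condition. By Lemma~\ref{le:mu}, the bounds in Theorem~\ref{thm:bound} follow from a statement about arbitrary families.

\begin{theorem}
\label{thm:monodromy}
A family with monodromy group $G$ satisfies $\dim B\leq 3\mu(G)$. A hyperelliptic family satisfies $\dim B\leq 2\mu(G)$. Both inequalities are strict if $\mu(G)\geq 2$.
\end{theorem}

\begin{proof}
Put $k=3$ for the first statement and $k=2$ for the second. Put $\epsilon=1$ if $\mu(G)\geq2$ and $\epsilon=0$ otherwise. Suppose that $\dim B>k\mu(G)-\epsilon$, and choose such a counterexample with $\mu(G)$ minimal. Then $G$ is nontrivial. Take $\omega_1,\omega_2$ as in Lemma~\ref{le:pair} and let $W_0$ be their span.

Let $x\in B_0(W_0)$ be Hodge generic. We claim that every leaf of $W_0$ through $x$ is dense. If $k=3$, we claim the same for $W_0+\cx\omega_3$, where $\omega_3$ is any pure form at $x$. If such a leaf is not dense, the group $G''$ in Proposition~\ref{prop:closure} is nontrivial, and the cost of the forms in $G''$ is at most $k\mu(G'')-\epsilon$. Hence
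\[
\dim B'\geq\dim B-k\mu(G'')+\epsilon>k\mu(G').
\]
This contradicts the minimality of $\mu(G)$ and proves the claim.

Let $L$ be a leaf of $W_0$ through $b$. It is dense. Put
\[
W=\bigcap_{x\in L}H^{1,0}_x,\qquad\text{so that}\qquad W^\perp=\sum_{x\in L}H^{1,0}_x .
\]
We show that $W$ satisfies the adjoint condition on every disc in $L$.

If $k=2$, the hyperelliptic involution acts by $-1$ on each $j^*\tilde\eta$ and so preserves the left side of \eqref{eq:adjoint}. It acts by $-1$ on the right side. Thus the adjoint forms vanish.

If $k=3$, consider the Hodge generic points $x\in L$ which lie on no other leaf of $W_0$. They are dense in $L$ in the analytic topology, so the pure forms $\omega_3$ at such points span $W^\perp$. A leaf of $W_0+\cx\omega_3$ through such a point is contained in $L$. It is therefore also a leaf of $W+\cx\omega_3$, and it is dense by the claim. The adjoint condition now follows from Proposition~\ref{prop:ceresa} below.

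Let $H'\subset H$ be the smallest $\MT$-stable rational subspace with $\omega_1\in H'_\cx$. It is a subvariation of Hodge structure and defines a morphism $\psi$ from $B$ to a moduli space of polarized abelian varieties. Since $\omega_1$ lies in a moving block, $H'$ has infinite monodromy, so $\psi$ is not constant. As $L$ is dense, there is a disc $\Delta$ in $L$, passing through a Hodge generic point, on which $\psi$ is not constant. All but countably many points of $\Delta$ are Hodge generic.

By Proposition~\ref{prop:disc} below, for $t$ in a nonempty open subset of $\Delta$ there are maps $f_t\colon X_t\to C$ to a fixed curve with $\omega_1\in f_t^*H^1(C,\cx)$. If $t$ is Hodge generic, then $f_t^*H^1(C,\ratls)$ is $\MT$-stable and so contains $H'$. Thus $\psi(t)$ is isogenous to an abelian subvariety of $\Jac(C)$. This leaves only countably many values for $\psi$ on an open subset of $\Delta$, a contradiction.
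\end{proof}

\begin{prop}
\label{prop:ceresa}
Let $W\subset H_\cx$ be a subspace. Suppose that $W^\perp$ is spanned by classes $\omega$ for which $W+\cx\omega$ has a dense leaf. Then $W$ satisfies the adjoint condition on every disc in $B_0(W)$.
\end{prop}

\begin{prop}
\label{prop:disc}
Suppose that $\dim W\geq 2$ and that $W$ satisfies the adjoint condition on a disc $\Delta$. Then there is a smooth projective curve $C$ such that, for all $t$ in a nonempty open subset of $\Delta$, there is a map $f_t\colon X_t\to C$ with $W\subset f_t^*H^{1,0}(C)$.
\end{prop}

These propositions are proved in the next two sections.

\paragraph{Intermediate special subvarieties.}

We turn to Theorem~\ref{thm:finite}, so $F$ now has degree $g$. We work in the moduli space $\mathcal{A}$ of principally polarized abelian varieties with symplectic level-three structure.

\begin{lemma}
\label{le:special}
Let $S\subset\mathcal{A}$ be a special subvariety containing a Hilbert modular variety for $F$. Then the derived group of its generic Mumford--Tate group is $\Res_{F_0/\ratls}\Sp_{2m}$ for a subfield $F_0\subset F$ with $[F:F_0]=m$. In particular $\dim S=g(m+1)/2$, and all points of $S$ have real multiplication by a fixed order in $F_0$.
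\end{lemma}

\begin{proof}
The derived group contains $\Res_{F/\ratls}\SL_2$. If $V_1,\dots,V_g$ are the eigenspaces of $F$, then
\[
\mathfrak{sp}(H_\cx)=\bigoplus_i\Sym^2V_i\oplus\bigoplus_{i<j}V_i\otimes V_j
\]
is a sum of pairwise non-isomorphic irreducible $\SL_2^g$-modules. The Lie algebra of the derived group thus consists of all $\Sym^2V_i$ and of the $V_i\otimes V_j$ for certain pairs $i\sim j$. For distinct $i,j,l$ we have $[V_i\otimes V_j,V_j\otimes V_l]=V_i\otimes V_l$. Hence $\sim$ defines an equivalence relation on the embeddings of $F$. It is Galois invariant, so its classes are the fibers of restriction to a subfield $F_0$.
\end{proof}

For an irreducible subvariety $Z\subset\mathcal{A}$, let $\langle Z\rangle$ be the smallest weakly special subvariety containing it. The \emph{defect} of $Z$ is $\dim\langle Z\rangle-\dim Z$. A closed irreducible subvariety of a variety $T\subset\mathcal{A}$ is \emph{weakly optimal} if every strictly larger irreducible subvariety of $T$ has strictly larger defect. The next theorem is \cite[Proposition~6.3]{DR}, whose Ax--Schanuel hypothesis was proved in \cite{MPT}; see also \cite[Theorem~8.2]{Gao}.

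\begin{theorem}
\label{thm:DR}
Let $T\subset\mathcal{A}$ be closed and irreducible. There are finitely many special subvarieties, each with a splitting $D_1\times D_2$ of its symmetric domain coming from a decomposition of its adjoint group over $\ratls$, with the following property. For every weakly optimal $Z\subset T$, the variety $\langle Z\rangle$ is the image of $D_1\times\{y\}$ for one of these splittings and some $y\in D_2$.
\end{theorem}

\begin{proof}[Proof of the finiteness in Theorem~\ref{thm:finite}]
Let $T$ be the closure of the Jacobian locus in $\mathcal{A}$. Consider a primitive component of $\RM$ of dimension greater than $\delta(g)$, and let $Z\subset T$ be the closure of a lift of it. The endomorphism ring at a very general point of $Z$ contains $\Ord$ and embeds in $\Ord$ by specialization, so it equals $\Ord$.

By \cite{Ribet}, the derived group of the generic Mumford--Tate group of $Z$ is $\Res_{F/\ratls}\SL_2$. This group is $\ratls$-simple, so it coincides with the monodromy group of $Z$. Hence $\langle Z\rangle$ is a Hilbert modular variety for $\Ord$ (see \cite{Moonen}).

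Choose a weakly optimal $Z'\supset Z$ whose defect is at most that of $Z$. The weakly special variety $\langle Z'\rangle$ contains special points, so it is special \cite{Moonen}. It is then described by Lemma~\ref{le:special}, with a subfield $F_0$ of degree $n=g/m$. Comparing defects gives
\begin{equation}
\label{eq:defect}
\dim Z\leq\dim Z'-\frac{g(m-1)}{2}.
\end{equation}
Note that $Z'$ contains Jacobians of smooth curves, since $Z$ does.

If $n=1$, then $\dim Z'\leq 3g-3$, and \eqref{eq:defect} gives $\dim Z\leq(g-1)(6-g)/2\leq\delta(g)$. If $n\geq 2$ and $m\geq 2$, then $\dim Z'\leq 3m-1$ by Theorem~\ref{thm:bound}. The right side of \eqref{eq:defect} is then at most $5-n$ for $m=2$, at most $8-3n$ for $m=3$, and negative for $m\geq 4$. In each case it is at most $\delta(g)$. We conclude that $m=1$, that is, $\langle Z\rangle=\langle Z'\rangle$.

Now apply Theorem~\ref{thm:DR} to $Z'$. The special subvariety it provides contains $\langle Z\rangle$, so its adjoint group is $\ratls$-simple by Lemma~\ref{le:special}. The splitting is therefore trivial, and $\langle Z\rangle$ belongs to a finite list. Our primitive component is one of the finitely many components of the locus of curves whose Jacobian lies in the image of $\langle Z\rangle$.
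\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
If infinitely many Jacobians have endomorphism ring $\Ord$, then $\RM$ has a primitive component of positive dimension. This component determines $\Ord$, so the first statement follows from Theorem~\ref{thm:finite}.

For the second statement, repeat the preceding proof with $T$ a component of the closure of the hyperelliptic locus. For $m\geq 2$ we now have $\dim Z'\leq 2m-1$. The right side of \eqref{eq:defect} is then at most $1-(g-4)(m-1)/2$, which is less than $1$ for $g\geq 5$. So $m=1$ whenever $\dim Z>0$.
\end{proof}

\section{The Ceresa cycle along isoperiodic leaves}
\label{sec:ceresa}

In this section we prove Proposition~\ref{prop:ceresa}.

\paragraph{The Ceresa extension.}

Let $\cE_x$ be the third relative cohomology group of the map $(j,-j)\colon X_x\sqcup X_x\to\Jac(X_x)$. These groups form a graded-polarizable variation of mixed Hodge structure $\cE$ on $B$ with an integral structure. It is admissible because it comes from geometry (see \cite{SZ,PS}). The image of $H^2(\Jac(X_x))$ in $H^2(X_x)\oplus H^2(X_x)$ is the diagonal, so there is an exact sequence
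\[
0\to\ratls(-1)\to\cE\to\textstyle\bigwedge^3H\to0 .
\]
Since $\ratls(-1)$ has type $(1,1)$, we have
\begin{equation}
\label{eq:fil}
\Fil^2\cE_x\cap\cx(-1)=0 .
\end{equation}
Hence every $\alpha\in\Fil^2_x\bigwedge^3H_\cx$ has a unique lift $s_x(\alpha)\in\Fil^2\cE_x$. The lift lies in $\Fil^3$ if $\alpha$ does.

Let $\bG$ be the Zariski closure of the monodromy of $H\oplus\cE$. It is an extension of $G$ by a vector subgroup $R\subset\Hom(\bigwedge^3H,\ratls(-1))$, and in particular it is connected. Let $M\subset\bigwedge^3H$ be the common kernel of the elements of $R$.

\begin{lemma}
\label{le:M}
If a subspace $W'\subset H_\cx$ has a dense leaf, then $\bigwedge^3W'\subset M_\cx$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the leaf and let $\alpha\in\bigwedge^3W'$. Along $\Lambda$ we have $s_x(\alpha)\in\Fil^3$. On the smooth locus of $\Lambda$, the derivative of $s_x(\alpha)$ lies in $\Fil^2$ by Griffiths transversality. It also lies in $\cx(-1)$, since $\alpha$ is constant. By \eqref{eq:fil}, $s_x(\alpha)$ is a constant vector $e$ along $\Lambda$.

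Let $\bD$ be the orbit attached to $H\oplus\cE$ in Theorem~\ref{thm:AS}. The projection $\pi\colon\bD\to\cD$ is an equivariant map of homogeneous spaces. Take $Y\subset\cD(W')$ as in Lemma~\ref{le:codim}. Then every component of $\pi^{-1}(Y)$ has codimension $\codim_B\Lambda$. The image of $\Lambda$ lies in the closed subset
\[
Y_e=\{\Fil^\bullet\in\pi^{-1}(Y): e\in\Fil^3\}.
\]
By Theorem~\ref{thm:AS}, $Y_e$ contains a whole component of $\pi^{-1}(Y)$.

The connected group $R(\cx)$ preserves this component. If $\Fil^\bullet$ is a point of it and $r\in R(\cx)$, then both $e$ and $r\cdot e=e+r(\alpha)$ lie in $\Fil^3$. Equation \eqref{eq:fil} holds on all of $\bD$, so $r(\alpha)=0$.
\end{proof}

\begin{lemma}
\label{le:flat}
If $\alpha\in M_\cx$ lies in $\Fil^2$ at two points $x,y\in B_0$, then $s_x(\alpha)=s_y(\alpha)$.
\end{lemma}

\begin{proof}
The generic Mumford--Tate group of $H\oplus\cE$ normalizes $\bG$ by \cite{Andre}. It therefore normalizes $R$ and preserves $M$. Thus $M$ and its preimage $\cE_M\subset\cE$ are subvariations.

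Let $q\colon\cE_M\to\cE_0$ be the projection to the coinvariants of the monodromy. By the theorem of the fixed part \cite{SZ}, applied to the dual of $\cE_M$, the map $q$ is a morphism onto a constant mixed Hodge structure. The group $\bG$ acts on $\cE_M$ through the semisimple group $G$, so the sequence of coinvariants
\[
0\to\ratls(-1)\to\cE_0\to M_G\to0
\]
is exact. The difference $s_x(\alpha)-s_y(\alpha)$ lies in $\cx(-1)$, and its image under $q$ lies in $\Fil^2\cE_0$. Hence it is zero.
\end{proof}

\paragraph{The derivative of the Ceresa periods.}

The following computation is a form of the formula of Collino and Pirola \cite{CP}.

\begin{proof}[Proof of Proposition~\ref{prop:ceresa}]
Let $\eta_1,\eta_2\in W$ and $\theta\in W^\perp$, and put $\alpha=\eta_1\wedge\eta_2\wedge\theta$. The hypothesis and Lemma~\ref{le:M} give $\alpha\in M_\cx$. On a disc $\Delta$ in $B_0(W)$ the class $\alpha$ lies in $\Fil^2$, so $s_t(\alpha)$ is constant by Lemma~\ref{le:flat}.

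Put $\tilde\alpha=\tilde\eta_1\wedge\tilde\eta_2\wedge\tilde\theta$. Its restriction to $\Jac(X_t)$ is a closed form of type $(3,0)+(2,1)$ which vanishes on curves. Together with the zero two-form on $X_t\sqcup X_t$, it is a relative cocycle representing $s_t(\alpha)$.

Choose a three-chain $\Sigma_0$ in the real torus $J$ with boundary $j_*X_0-(-j)_*X_0$. Adding the chains swept out by the two curves over the segment $[0,t]$ gives its flat continuation $\Sigma_t$. Since $-1$ acts on $\tilde\alpha$ by $-1$, equation \eqref{eq:adjoint} yields
\[
0=\int_{\Sigma_t}\tilde\alpha-\int_{\Sigma_0}\tilde\alpha
=\pm2\int_{\cX|_{[0,t]}}j^*\tilde\alpha
=\pm2\int_0^t\Big(\int_{X_u}\gamma_u(\eta_1,\eta_2)\wedge\theta\Big)du .
\]
Differentiating in $t$ shows that $\gamma_t(\eta_1,\eta_2)$ is orthogonal to every $\theta\in W^\perp$. So it lies in $W$.
\end{proof}

\section{Discs satisfying the adjoint condition}
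\label{sec:discs}

We now prove Proposition~\ref{prop:disc}. Put $w=\dim W$. The forms $j^*\tilde\eta$, for $\eta\in W$, make up a closed holomorphic one-form on $\cX$ with values in $W^*$. In local coordinates $(x,t)$ we write it as $dz=z_x\,dx+z_t\,dt$. The adjoint condition says that
\begin{equation}
\label{eq:Phi}
z_t\wedge z_x=\Phi_t(z_x)
\end{equation}
for a linear map $\Phi_t\colon W^*\to\bigwedge^2W^*$, the transpose of $\gamma_t$. This map is holomorphic in $t$.

\begin{lemma}
\label{le:translation}
There is a holomorphic map $a\colon\Delta\to W^*$ with $\Phi_t(v)=a(t)\wedge v$ for all $v\in W^*$.
\end{lemma}

\begin{proof}
Since $w\geq2$, the maps $v\mapsto a\wedge v$ form a linear space isomorphic to $W^*$. It suffices to show that $\Phi_t$ lies in this space for a dense set of $t$. We may thus fix $t$ so that the kernel $I_t$ of $\Sym^2W\to H^0(X_t,K_{X_t}^2)$ has minimal dimension. Then every $Q\in I_t$ extends to a holomorphic family of elements of the nearby kernels.

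Let $\Gamma\subset\proj(W^*)$ be the image of $X_t$ under $[z_x]$. It is a nondegenerate irreducible curve, and $I_t$ is the space of quadrics containing it. Choose a general $\eta_0\in W$, and let $K\subset W^*$ be the hyperplane it defines. Let $\iota$ be contraction with $\eta_0$ and put
\[
P=-\iota\circ\Phi_t\colon W^*\to K .
\]
On $X_t$ write $\eta_0=f\,dx$ and $z_x=fu$. Then $u$ is a $W^*$-valued rational function on $\Gamma$ with $\langle u,\eta_0\rangle=1$. Contracting \eqref{eq:Phi} gives
\begin{equation}
\label{eq:zt}
z_t=\lambda u+Pu,\qquad\text{where }\lambda=\langle z_t,\eta_0\rangle .
\end{equation}

We claim that $P$ acts on $K$ as a scalar. This is clear for $w=2$, so let $w\geq3$. There are two cases.

Suppose first that $\deg\Gamma\geq w$. By \eqref{eq:Phi} we have $v\wedge\Phi_t(v)=0$ for every $v$ in the cone over $\Gamma$. If moreover $v\in K$, contraction gives $v\wedge Pv=0$. So the points of the hyperplane section are eigenvectors of $P|_K$. There are at least $w$ of them, and any $w-1$ form a basis of $K$ by the general position theorem \cite[Chapter~III]{ACGH}. Hence $P|_K$ is scalar.

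Otherwise $\deg\Gamma=w-1$, and $\Gamma$ is a rational normal curve. Let $Q\in I_t$, viewed as a symmetric bilinear form and extended to nearby $t$. Differentiating $Q(z_x,z_x)=0$ in $t$ gives
\[
\dot Q(z_x,z_x)+2Q(z_x,z_{tx})=0 .
\]
By \eqref{eq:zt} we have $z_{tx}=\lambda_xu+\lambda u_x+Pu_x$. Since $Q(u,u)=Q(u,u_x)=0$, we obtain
\[
\dot Q(u,u)\,\eta_0=-2\,Q(u,P\,du).
\]
The function $\dot Q(u,u)$ and the one-form $Q(u,P\,du)$ are pulled back from $\Gamma\cong\proj^1$. The nonzero holomorphic form $\eta_0$ is not the pullback of a meromorphic form on $\proj^1$. Therefore both sides vanish.

The quadrics in $I_t$ cut out $\Gamma$ as a scheme, so $Pu_x$ lies in the tangent space $\cx u+\cx u_x$ to the cone. It also lies in $K$, so it is a multiple of $u_x$. The factor is an eigenvalue of $P|_K$ and hence locally constant in $x$. The values of $u_x$ on any open set span $K$, because $\Gamma$ is nondegenerate. This proves the claim.

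By the claim, $Pv=\kappa v+\langle v,\eta_0\rangle a$ for some $\kappa\in\cx$ and $a\in W^*$. Now \eqref{eq:Phi} and \eqref{eq:zt} give $\Phi_t(u)=a\wedge u$. The values of $u$ span $W^*$, and the lemma follows.
\end{proof}

What remains is the Castelnuovo--de Franchis argument over a disc, as in \cite{GST}.

\begin{proof}[Proof of Proposition~\ref{prop:disc}]
Choose a basis $\eta_0,\dots,\eta_{w-1}$ of $W$ and put
\[
\hat\eta_i=j^*\tilde\eta_i-\langle a(t),\eta_i\rangle\,dt .
\]
These are closed holomorphic one-forms on $\cX$. By \eqref{eq:Phi} and Lemma~\ref{le:translation}, their pairwise wedge products vanish. Thus $\hat\eta_i=u_i\hat\eta_0$ for meromorphic functions $u_i$ on $\cX$ with $du_i\wedge\hat\eta_0=0$. The function $u_1$ is nonconstant on each fiber. So $\hat\eta_0=v\,du_1$ for a meromorphic function $v$, and $dv\wedge du_1=0$.

Near a general point of $\cX$, the pair $(u_1,t)$ is a coordinate system in which $v$ and all $u_i$ depend only on $u_1$. The images of the nearby fibers under $(u_1,\dots,u_{w-1},v)$ are irreducible algebraic curves in $(\proj^1)^w$ with a common open subset, so they coincide. Let $C$ be the normalization of this curve and $f_t\colon X_t\to C$ the induced map. The form $\eta_i=u_iv\,du_1$ on $X_t$ is the pullback of a meromorphic form on $C$. That form has no poles, because $\eta_i$ has none.
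\end{proof}

\section{Components of large dimension}
\label{sec:examples}

It remains to prove the sharpness statements in Theorems~\ref{thm:finite} and~\ref{thm:bound}.

\paragraph{Dihedral covers.}

We recall a construction from \cite{Ell,AlP}. Let $p=2n+1\geq7$ be prime, let $C$ be a hyperelliptic curve of genus $m+1$, and let $\xi\in\Jac(C)$ have order $p$. Let $\tilde C\to C$ be the corresponding \'etale cyclic cover, with deck group generated by $\tau$. The hyperelliptic involution lifts to an involution $\sigma$ with $\sigma\tau\sigma=\tau^{-1}$. Put $X=\tilde C/\sigma$.

The eigenspaces of $\tau$ on $H^{1,0}(\tilde C)$ are the spaces $H^0(C,K_C+i\xi)$. The involution $\sigma$ exchanges $i$ with $-i$ and acts by $-1$ for $i=0$. Hence $H^{1,0}(X)$ is the direct sum of the $m$-dimensional spaces
\[
U_i=\{\alpha+\sigma^*\alpha:\alpha\in H^0(C,K_C+i\xi)\},\qquad 1\leq i\leq n .
\]
So $X$ has genus $mn$, and $\tau+\tau^{-1}$ gives real multiplication by $\zed[\zeta_p+\zeta_p^{-1}]$, with eigenspaces $U_i$.

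Albano and Pirola \cite{AlP} proved that $(C,\xi)\mapsto X$ is generically finite for $p\geq7$. The curves $X$ therefore have $2m+1$ moduli. For $m=1$ and $m=2$ this is the bound of Theorem~\ref{thm:bound}, whose proof is now complete.

\paragraph{Enlarging the field.}

The next lemma is a version of a standard density argument; compare \cite{CoP,KU}. Consider a family with real multiplication by a field $F_0$ of degree $n=g/m$, and any point $b\in B$. Let $U_1,\dots,U_n\subset H_b^{1,0}$ be the eigenspaces of $F_0$. We write $\omega\cdot\omega'\in T_b^*B$ for the image of $\omega\omega'\in\Sym^2U_i$ under the codifferential of the period map.

\begin{lemma}
\label{le:density}
Suppose that the $U_i$ have bases, with union $\omega_1,\dots,\omega_g$, satisfying the following condition. For all $k\neq l$, the covectors $\omega_k\cdot\omega_k$ and $\omega_l\cdot\omega_l$, together with the $g(m-1)/2$ products of two distinct basis vectors of the same $U_i$, are linearly independent. Then every totally real extension $F/F_0$ of degree $m$ contains an order $\Ord$ such that $\RM$ has a primitive component of dimension at least $\dim B-g(m-1)/2$.
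\end{lemma}

\begin{proof}
The condition on the bases is Zariski open, and the unitary group is Zariski dense in the general linear group. So we may assume that the bases are orthonormal. The real and imaginary parts of the $\omega_k$ then span mutually orthogonal symplectic planes $P_k$, which split the eigenspaces $V_i\subset H_\reals$ of $F_0$.

The period map sends a neighborhood of $b$ to a product $\half_m^n$ of Siegel spaces. The Hodge structures compatible with the splitting $(P_k)$ form a polydisc $\half^g\subset\half_m^n$, with coordinates $\tau_1,\dots,\tau_g$. The hypothesis says that the period map is transverse to this polydisc at $b$, and that the $d\tau_k$ are pairwise independent on its preimage. For every nearby splitting, the preimage therefore contains a connected submanifold $S$ of codimension $g(m-1)/2$ on which the $d\tau_k$ are pairwise independent.

As a symplectic $F_0$-vector space, $H$ is isomorphic to $F^2$ with the form $\mathrm{Tr}_{F/F_0}\circ\det$. Thus the action of $F_0$ extends to a self-adjoint action of $F$. The group $\prod_i\Sp(V_i)$ acts transitively on the ordered splittings, and the rational points of $\Res_{F_0/\ratls}\Sp_{2m}$ are dense in it. We can therefore choose the nearby splitting, again denoted $(P_k)$, to consist of the eigenspaces of such an action of $F$. The Jacobians over $S$ then have real multiplication by the order $\Ord\subset F$ preserving the integral lattice.

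An endomorphism of the Jacobian at a very general point of $S$ remains an endomorphism on all of $S$. Its components $P_k\to P_l$ are morphisms of real Hodge structures. A nonzero component with $k\neq l$ would make $\tau_l$ a M\"obius function of $\tau_k$ on $S$. A non-scalar component with $k=l$ would make $\tau_k$ constant. Both are excluded, so the endomorphism lies in $F$. Hence a component of $\RM$ containing the image of $S$ is primitive.
\end{proof}

\paragraph{Genus four and five.}

Take $F_0=\ratls$ and $B$ \'etale over the moduli stack of curves, so that $T_b^*B=H^0(X_b,K_{X_b}^2)$. The condition of Lemma~\ref{le:density} says that every nonzero quadric containing the canonical curve has at least three nonzero diagonal coefficients.

In genus four this holds for a canonical curve on the quadric $\sum\omega_k^2=0$. In genus five it holds for the smooth canonical curve
\[
\sum\omega_k^2=\sum a_k\omega_k^2=\sum a_k^2\omega_k^2=0
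\]
with distinct $a_1,\dots,a_5$, since a nonzero polynomial of degree at most two has at most two roots. Every totally real quartic field thus gives a primitive component of dimension at least three, and every totally real quintic field gives one of dimension at least two.

\paragraph{Genus six.}

Here we start from the five-dimensional dihedral family with $p=7$ and $m=2$.

\begin{prop}
\label{prop:six}
At a general point, this family satisfies the condition of Lemma~\ref{le:density}.
\end{prop}

\begin{proof}
The cotangent space $T^*$ consists of the quadratic differentials on $\tilde C$ which are invariant under $\sigma$ and $\tau$. Up to a constant, the product on $U_i$ is
\[
(\alpha+\sigma^*\alpha)\cdot(\beta+\sigma^*\beta)=\alpha\,\sigma^*\beta+\beta\,\sigma^*\alpha .
\]

We first check that $\Sym^2U_i\to T^*$ is injective. As $\dim U_i=2$, a nonzero element of the kernel is a product. It gives a nonconstant function $f=\alpha/\beta$ on $C$ of degree at most four with $\sigma^*f=-f$. Each of the eight Weierstrass points is a zero or a pole of $f$. So $K_C+i\xi$ is a sum of four Weierstrass points, and $2i\xi=0$, which is false.

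The three-dimensional images $N_1,N_2,N_3$ span $T^*$ at a general point, because the period map is generically finite. The moduli space of pairs $(C,\xi)$ is irreducible, since the hyperelliptic monodromy modulo $7$ is the full symplectic group (see \cite{AcP}). Replacing $\xi$ by $2\xi$ permutes the $N_i$ cyclically. If two of them coincided generically, then all three would, and they could not span $T^*$. So they are distinct.

Choose general bases $\omega_i,\omega_i'$ of the $U_i$. Then $q_i=\omega_i\cdot\omega_i'$ is a general element of $N_i$. We must show that $q_1,q_2,q_3$ and any two of the six squares span $T^*$. The images of $N_2$ and $N_3$ in the plane $T^*/N_1$ are nonzero and span it. Hence
\begin{equation}
\label{eq:span}
N_1+\cx q_2+\cx q_3=T^*,
\end{equation}
and likewise with the indices permuted. This settles the case of two squares from the same $U_i$.

By symmetry it remains to treat the squares of $\omega_1$ and $\omega_2$. The space $A=\omega_1\cdot U_1+\cx q_3$ has dimension three, and $A+N_2=T^*$ by \eqref{eq:span} with permuted indices. So $A\cap N_2$ is a line. A nonzero element of $\Sym^2U_2$ has at most two linear factors, so for general $\omega_2$ this line does not lie in $\omega_2\cdot U_2$. Therefore $A+\omega_2\cdot U_2=T^*$, as required.
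\end{proof}

By Lemma~\ref{le:density}, every totally real quadratic extension of $\ratls(\zeta_7+\zeta_7^{-1})$ gives a primitive component of dimension at least two in genus six. In each of the genera $4$, $5$ and $6$ we have now found primitive components of dimension at least $\delta(g)$ for infinitely many fields. By the finiteness proved in Section~\ref{sec:reduction}, all but finitely many of them have dimension exactly $\delta(g)$. This completes the proof of Theorem~\ref{thm:finite}.

\begin{thebibliography}{ACGH85}

\bibitem[AcP07]{AcP} J.~Achter and R.~Pries, \emph{The integral monodromy of hyperelliptic and trielliptic curves}, Math. Ann. 338 (2007).

\bibitem[AlP16]{AlP} A.~Albano and G.~P. Pirola, \emph{Dihedral monodromy and Xiao fibrations}, Ann. Mat. Pura Appl. 195 (2016); arXiv:1406.6308.

\bibitem[And92]{Andre} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

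\bibitem[ACZ20]{ACZ} Y.~Andr\'e, P.~Corvaja and U.~Zannier, \emph{The Betti map associated to a section of an abelian scheme}, with an appendix by Z.~Gao, Invent. Math. 222 (2020).

\bibitem[ACGH85]{ACGH} E.~Arbarello, M.~Cornalba, P.~Griffiths and J.~Harris, \emph{Geometry of algebraic curves, Vol.~I}, Springer, 1985.

\bibitem[BM11]{BM} M.~Bainbridge and M.~M\"oller, \emph{The locus of real multiplication and the Schottky locus}, arXiv:1107.3832.

\bibitem[BT22]{BT} B.~Bakker and J.~Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, arXiv:2208.05182.

\bibitem[BKU24]{BKU} G.~Baldi, B.~Klingler and E.~Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).

\bibitem[Che26]{Chen} J.~Chen, \emph{On the Coleman--Oort conjecture}, arXiv:2612.29287.

\bibitem[Chi21]{Chiu} K.~C.~T. Chiu, \emph{Ax--Schanuel for variations of mixed Hodge structures}, arXiv:2101.10968.

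\bibitem[CGT92]{CGT} C.~Ciliberto, G.~van der Geer and M.~Teixidor i Bigas, \emph{On the number of parameters of curves whose Jacobians possess nontrivial endomorphisms}, J. Algebraic Geom. 1 (1992).

\bibitem[CP95]{CP} A.~Collino and G.~P. Pirola, \emph{The Griffiths infinitesimal invariant for a curve in its Jacobian}, Duke Math. J. 78 (1995).

\bibitem[CoP90]{CoP} E.~Colombo and G.~P. Pirola, \emph{Some density results for curves with non-simple Jacobians}, Math. Ann. 288 (1990).

\bibitem[DR18]{DR} C.~Daw and J.~Ren, \emph{Applications of the hyperbolic Ax--Schanuel conjecture}, Compositio Math. 154 (2018).

\bibitem[dJZ07]{dJZ} J.~de Jong and S.-W. Zhang, \emph{Generic abelian varieties with real multiplication are not Jacobians}, in: Diophantine geometry, Ed. Norm., Pisa, 2007.

\bibitem[Ell01]{Ell} J.~Ellenberg, \emph{Endomorphism algebras of Jacobians}, Adv. Math. 162 (2001).

\bibitem[Gao20]{Gao} Z.~Gao, \emph{Mixed Ax--Schanuel for the universal abelian varieties and some applications}, Compositio Math. 156 (2020).

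\bibitem[GK24]{GK} Z.~Gao and B.~Klingler, \emph{The Ax--Schanuel conjecture for variations of mixed Hodge structures}, Math. Ann. 388 (2024).

\bibitem[GZ24]{GZ} Z.~Gao and S.-W. Zhang, \emph{Heights of Ceresa and Gross--Schoen cycles}, arXiv:2407.01304.

\bibitem[GST19]{GST} V.~Gonz\'alez-Alonso, L.~Stoppino and S.~Torelli, \emph{On the rank of the flat unitary summand of the Hodge bundle}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem[Hai99]{Hain} R.~Hain, \emph{Locally symmetric families of curves and Jacobians}, in: Moduli of curves and abelian varieties, Vieweg, 1999.

\bibitem[KU23]{KU} N.~Khelifa and D.~Urbanik, \emph{Existence and density of typical Hodge loci}, arXiv:2303.16179.

\bibitem[MPT19]{MPT} N.~Mok, J.~Pila and J.~Tsimerman, \emph{Ax--Schanuel for Shimura varieties}, Ann. of Math. 189 (2019).

\bibitem[Moo98]{Moonen} B.~Moonen, \emph{Linearity properties of Shimura varieties, I}, J. Algebraic Geom. 7 (1998).

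\bibitem[MO13]{MO} B.~Moonen and F.~Oort, \emph{The Torelli locus and special subvarieties}, in: Handbook of moduli, Vol.~II, International Press, 2013.

\bibitem[PS08]{PS} C.~Peters and J.~Steenbrink, \emph{Mixed Hodge structures}, Springer, 2008.

\bibitem[PT20]{PT} G.~P. Pirola and S.~Torelli, \emph{Massey products and Fujita decompositions on fibrations of curves}, Collect. Math. 71 (2020).

\bibitem[Rib83]{Ribet} K.~Ribet, \emph{Hodge classes on certain types of abelian varieties}, Amer. J. Math. 105 (1983).

\bibitem[SZ85]{SZ} J.~Steenbrink and S.~Zucker, \emph{Variation of mixed Hodge structure, I}, Invent. Math. 80 (1985).

\end{thebibliography}

\end{document}
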